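\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ent}[1]{\mathbf{H}[#1]}
\newcommand{\I}[1]{\mathbf{I}[#1]}
\newcommand{\D}[1]{\operatorname{D}[#1]}
\newcommand{\dist}[2]{\operatorname{d}[#1;#2]}
\newcommand{\dl}[2]{\operatorname{d}_{\lambda}[#1;#2]}

\begin{document}

\title{On the exponent in Marton's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the asymptotically optimal exponent in the polynomial Freiman--Ruzsa theorem. In an abelian group of exponent $m$, a set $A$ of doubling $K$ is covered by $mK^{\frac12\log_2 m+O(\log\log 4m)}$ cosets of a subgroup of size at most $|A|$, and the constant $\frac12$ cannot be lowered.
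\end{abstract}

\maketitle

\section{Introduction}

Marton's conjecture, also called the polynomial Freiman--Ruzsa conjecture, says that in bounded torsion a set of small doubling is efficiently covered by cosets of a subgroup. This paper is about the exponent in that statement. For $m\geq2$, let $C(m)$ be the least constant with the following property.

\begin{quote}
\emph{If $G$ is an abelian group with $mG=0$, and $A\subseteq G$ is a finite non-empty set with $|A+A|\leq K|A|$, then $A$ is covered by at most $mK^{C(m)}$ cosets of a subgroup of size at most $|A|$.}
\end{quote}

\noindent The factor $m$ allows for sets such as $\Z/p\Z\setminus\{0\}$.

Ruzsa~\cite{ruzsa} recorded the conjecture and proved a bound exponential in a power of $K$. Sanders~\cite{sanders} obtained a quasipolynomial bound. The conjecture was proved by Gowers, Green, Manners and Tao, first for $m=2$ with $C(2)\leq12$ in~\cite{ggmt}, and then for all $m$, with $(2K)^{O(m^3)}$ cosets, in~\cite{ggmt2}. Liao~\cite{liao} showed that $C(2)\leq9$. Our main theorem extends the result of~\cite{ggmt} to every $m$ with the correct leading term.

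\begin{theorem}\label{main}
We have $C(m)=\frac12\log_2m+O(\log\log 4m)$.
\end{theorem}

The upper bound comes from the case $\lambda=\frac12$ of the next result, which trades the number of cosets against the size of their union. From now on all logarithms and entropies are to base $2$, and
\[ L\coloneqq\log m,\qquad \ell\coloneqq\log\log 4m. \]

\begin{theorem}\label{tradeoff}
Fix $0<\lambda<1$. If $mG=0$ and $A\subseteq G$ is finite and non-empty with $|A+A|\leq K|A|$, then some finite subgroup $H\leq G$ satisfies
\begin{equation}\label{eq:tradeoff}
|A+H|\leq K^{\lambda(1-\lambda)L+O(\ell)}\,|A|^{\lambda}|H|^{1-\lambda}.
\end{equation}
In particular $A$ meets at most $K^{\lambda L+O(\ell)}$ cosets of $H$, and their union has size at most $K^{(1-\lambda)L+O(\ell)}|A|$. For each $m$, the exponent in~\eqref{eq:tradeoff} cannot be made smaller than $\lambda(1-\lambda)L-1$, even for large $K$.
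\end{theorem}

\subsubsection*{Entropy methods}
As in~\cite{ggmt}, we work with finitely supported random variables. For $G$-valued $X,Y$ with independent copies $X',Y'$, put
\[ \dl XY\coloneqq\ent{X'-Y'}-\lambda\ent X-(1-\lambda)\ent Y. \]
The case $\lambda=\frac12$ is the entropic Ruzsa distance $\dist XY$. Passing from a set to its entropic doubling can lose a factor of $2$, which we cannot afford. We therefore also use
\[ \D{X;Y}\coloneqq\max\ent{\tilde X+\tilde Y}-\tfrac12\ent X-\tfrac12\ent Y,\qquad \D X\coloneqq\D{X;X}, \]
where the maximum is over \emph{all} couplings $(\tilde X,\tilde Y)$ of $X$ and $Y$. Apart from the sign of $Y$, this is the maximal Ruzsa distance of Green, Manners and Tao~\cite{gmt} and of Lau and Nair~\cite{lau-nair}.

\begin{theorem}\label{maximal}
Fix $0<\lambda<1$. If $mG=0$ and $X^0$ is a $G$-valued random variable, then the uniform distribution $U_H$ on some finite subgroup $H$ satisfies
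\[ \dl{X^0}{U_H}\leq\bigl(\lambda(1-\lambda)L+O(\ell)\bigr)\D{X^0}. \]
\end{theorem}

This also gives the optimal leading constant in the usual entropic form of the conjecture, for which~\cite[Theorem 1.3]{ggmt2} has $O(m^3)$.

\begin{theorem}\label{entropic}
If $mG=0$ and $X_1,X_2$ are $G$-valued random variables, then some finite subgroup $H$ satisfies
\[ \dist{X_1}{U_H}+\dist{X_2}{U_H}\leq\bigl(L+O(\ell)\bigr)\dist{X_1}{X_2}. \]
The best possible constant here is at least $L-O(1)$.
\end{theorem}

\subsubsection*{Further remarks}
The proof covers $m=2$ and does not use the main theorems of~\cite{ggmt,ggmt2}. It does not improve Liao's numerical bound for $C(2)$, since there the error term dominates. We have also not been able to decide whether $O(\ell)$ can be replaced by $O(1)$.

\subsubsection*{Notation}
Implied constants may depend on $\lambda$ and on nothing else. We write $B^{*j}$ for the sum of $j$ independent copies of $B$, and call $B$ \emph{symmetric} if it has the same distribution as $-B$. The entropy inequalities we need are listed in Appendix~\ref{app:entropy}.

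\section{Minimizing the maximal distance}\label{sec:min}

Finitely many elements of $G$ generate a finite group, so we assume that $G$ is finite. Fix $\lambda$ and $X^0$, and set
\[ P\coloneqq\lceil C_0L\rceil,\qquad \Lambda\coloneqq\lambda(1-\lambda)L+C_1\log P. \]
Here $C_1$ is sufficiently large in terms of $\lambda$, and $C_0$ is sufficiently large in terms of $\lambda$ and $C_1$. Thus $P$ is large and $L,\Lambda\leq P$. In Sections~\ref{sec:first}--\ref{sec:end}, implied constants do not depend on $C_0$ or $C_1$.

Consider the functional
\[ \tau[X;Y]\coloneqq\Lambda\D{X;Y}+\tfrac12\dl{X^0}X+\tfrac12\dl{X^0}Y. \]
It is a continuous function of the two distributions, because a coupling can be perturbed to a nearby coupling of any nearby marginals. Hence it has a minimum.

\begin{proposition}\label{key}
If $(X,Y)$ minimizes $\tau$, then $\D{X;Y}=0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{maximal}, assuming Proposition~\ref{key}]
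Take a minimizer, with $X,Y$ independent. Then $\ent{X+Y}=\ent X=\ent Y$, so $X+Y$ is independent of $Y$. The distribution of $X$ is therefore invariant under the group $H$ generated by differences of values of $Y$. Thus $\ent X\geq\log|H|\geq\ent Y$, and equality forces $X$ and $Y$ to be uniform on cosets of $H$. Using~\eqref{self},
\[ \dl{X^0}{U_H}=\tau[X;Y]\leq\tau[X^0;X^0]\leq(\Lambda+2)\D{X^0}.\qedhere \]
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{entropic}]
Let $\Lambda'=L/4+O(\ell)$, with $\Lambda'\geq1$, be the constant in Theorem~\ref{maximal} for $\lambda=\frac12$. Choose $X,Y$ to minimize
\[ \tau'\coloneqq2\Lambda'\dist XY+\tfrac12\dist{X_1}X+\tfrac12\dist{X_2}Y, \]
and put $k\coloneqq\dist XY$. Comparison with $(X_1,X_2)$ gives
\[ 2\Lambda'k\leq\tau'\leq(2\Lambda'+2)\dist{X_1}{X_2}. \]
Let $Z\coloneqq X-X'$ and $Z'\coloneqq Y-Y'$, where $X',Y'$ are independent copies. We have $\I{X:Z}=\dist XX\leq2k$, and likewise $\I{Y:Z'}\leq2k$. Minimality and~\eqref{conditioning} give $\dist{X|Z}{Y|Z'}\geq k-k/(2\Lambda')$. The fibring identity~\cite[Corollary 4.2]{ggmt} implies that
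\[ \dist Z{Z'}+\dist{X|Z}{Y|Z'}\leq2k. \]
As $Z$ is symmetric,~\eqref{D-upper} now yields $\D Z\leq2\dist Z{Z'}\leq(2+1/\Lambda')k$. Hence $\dist Z{U_H}\leq(2\Lambda'+1)k$ for some $H$. By~\eqref{kv} we have $\dist XZ\leq\frac32\dist XX\leq3k$, and so $\dist YZ\leq4k$. The triangle inequality gives
\[ \dist{X_1}{U_H}+\dist{X_2}{U_H}\leq2\tau'+10k\leq(4\Lambda'+O(1))\dist{X_1}{X_2}.\qedhere \]
\end{proof}

\section{Plan of the proof}

From now until the end of Section~\ref{sec:end}, $(X,Y)$ is a minimizer of $\tau$, and we suppose for a contradiction that
\[ \delta\coloneqq\D{X;Y}>0. \]
The use of a minimizer, of a fibring inequality, and of the Balog--Szemer\'edi--Gowers lemma in an endgame all come from~\cite{ggmt}. The variables to which we apply these tools are different.

The first estimate produces a symmetric variable $B$, within $O(\delta)$ of $X$ and $Y$, whose long sums $Z=B^{*j}$ still have $\D Z$ at most about $\delta$. The second says that for independent copies $B_1,\dots,B_n$ and integers $|c_i|\leq q$,
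\[ \ent{c_1B_1+\dots+c_nB_n}\leq\ent B+(\log q+O(\log P))\delta. \]
It matters that the coefficient of $\log q$ is exactly $\delta$, although $n$ may be a power of $P$.

In the endgame we apply a random $r\times n$ matrix over $\Z/m\Z$ to $(B_1,\dots,B_n)$, with $r\approx\lambda n$. Its row span is generated by vectors with entries of size about $m^{1-\lambda}$. The entropy of the image therefore exceeds $r\ent B$ by at most about $n\lambda(1-\lambda)L\delta$. For well chosen $n$ and $r$, we deduce that the last coordinate of the image, conditioned on the others, lies within about $\lambda(1-\lambda)L\delta$ of $B$. The sum of two random rows is again a random row, and we use this to turn that coordinate into a variable with $\operatorname{D}=O(\delta/P)$. Such a variable contradicts minimality.

\subsubsection*{A motivating example}
Let $m$ be a large prime and let $B$ be uniform on an interval of length $m^\theta$ in $G=\Z/m\Z$, so that $\D B\approx1$. About $\theta n$ random linear forms in $B_1,\dots,B_n$ are jointly nearly uniform, after which they determine all further forms. The $r$th form, given the earlier ones, is thus uniform on $G$ if $\lambda<\theta$ and constant if $\lambda>\theta$. The corresponding distances from $B$ are $\lambda(1-\theta)L$ and $(1-\lambda)\theta L$. Each is at most $\lambda(1-\lambda)L$ in its range.

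\section{Fibring lemmas}

We begin with a version of the fibring inequality for $\operatorname{D}$.

\begin{lemma}\label{fibring}
Let $S=U+V$ with $U,V$ independent, and let $S'=U'+V'$ with $U',V'$ independent. Then, for $(s,s')$ drawn from a suitable coupling of $S$ and $S'$,
\[ \D{S;S'}+\E\,\D{(V|S=s);(V'|S'=s')}\leq\D{U;U'}+\D{V;V'}. \]
\end{lemma}

\begin{proof}
Couple $S,S'$ optimally. Given their values, couple the conditional distributions of $V,V'$ optimally, and put $U=S-V$ and $U'=S'-V'$. The pairs $(U,V)$ and $(U',V')$ have their original distributions, and
\[ \ent{U+U'}+\ent{V+V'}\geq\ent{S+S',V+V'}\geq\ent{S+S'}+\ent{V+V'|S,S'}. \]
Subtract half of the identity $\ent U+\ent V=\ent S+\ent{V|S}$ and half of its primed version.
\end{proof}

The second lemma lets us add a variable that depends arbitrarily on the existing summands. It is an entropic relative of Petridis's inequality~\cite{petridis}; see~\cite{lau-nair,nnz} for other inequalities involving maximal couplings. Write
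\[ a[V;Z]\coloneqq\max\ent{\tilde Z+\tilde V}-\ent Z, \]
with the maximum over all couplings. Thus $a[Z;Z]=\D Z$.

\begin{lemma}\label{dependent}
Let $Z,W,V$ be jointly distributed, with $Z$ independent of $W$. For every integer $q$,
\[ \ent{qZ+W+qV}\leq\ent{qZ+W}+a[V;Z]. \]
\end{lemma}

\begin{proof}
Put $S=qZ+W$. Given $(S,V)$, sample $(\tilde Z,\tilde W)$ from the conditional distribution of $(Z,W)$ given $S$ alone. Then $(\tilde Z,\tilde W)$ is distributed as $(Z,W)$, and $S+qV=q(\tilde Z+V)+\tilde W$. Hence
\begin{align*}
\ent{\tilde Z+V}+\ent W\geq\ent{\tilde Z+V,\tilde W}&\geq\ent{S+qV}+\ent{\tilde Z,\tilde W|S,V}\\
&=\ent{S+qV}+\ent Z+\ent W-\ent S.\qedhere
\end{align*}
\end{proof}

\section{First estimate: long sums}\label{sec:first}

\begin{proposition}\label{growth}
There is a symmetric variable $B$ with $\dl XB\leq8\delta$ and $\dl YB\leq8\delta$ such that, for every integer $t\geq0$ with $2t+5\leq\Lambda$,
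\begin{equation}\label{eq:growth}
\D{B^{*2^t}}\leq\Bigl(1+\frac{2t+5}{\Lambda}\Bigr)\delta\leq2\delta.
\end{equation}
\end{proposition}

\begin{proof}
Let $\xi_1,\xi_2,\dots$ be independent, with distributions repeating the pattern $X,Y,-X,-Y$. Define $\xi'_1,\xi'_2,\dots$ likewise with the pattern $Y,X,-Y,-X$. Let $S_j,S'_j$ be the partial sums, and put
\[ b_j\coloneqq\tfrac12\bigl(\ent{S_j}+\ent{S'_j}-\ent X-\ent Y\bigr). \]
We have $\I{\xi_{j+1}:S_{j+1}}=\ent{S_{j+1}}-\ent{S_j}$, and similarly with primes. The quantity $\operatorname{D}$ is unchanged when its arguments are swapped or both negated. So minimality of $\tau$ and~\eqref{conditioning} give, for any coupling $(s,s')$ of $S_{j+1}$ and $S'_{j+1}$,
\[ \E\,\D{(\xi_{j+1}|S_{j+1}=s);(\xi'_{j+1}|S'_{j+1}=s')}\geq\delta-\frac{b_{j+1}-b_j}{\Lambda}. \]
Since $\D{\xi_{j+1};\xi'_{j+1}}=\delta$ and $b_1=0$, Lemma~\ref{fibring} and induction show that
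\begin{equation}\label{Sj}
\D{S_j;S'_j}\leq\delta+b_j/\Lambda.
\end{equation}

For even $j$, the variables $S_j,S'_j$ have the same distribution. We have $b_2\leq\delta$, so $\D{S_2}\leq2\delta$. By~\eqref{self}, $b_4=b_2+\dist{S_2}{S_2}\leq5\delta$. Put $B\coloneqq S_4$. It is symmetric, and $S_{4j}$ is distributed as $B^{*j}$, so
\[ b_{8j}\leq b_{4j}+\D{B^{*j}}. \]
Together with~\eqref{Sj}, this proves both $b_{4\cdot2^t}\leq(2t+5)\delta$ and~\eqref{eq:growth} by induction on $t$.

Finally $\ent B\geq\ent X$ and $|\ent X-\ent Y|\leq2\delta$, so
\[ \dl XB\leq\ent{S_5}-\ent X\leq\ent{S_8}-\ent X\leq b_8+\delta\leq8\delta. \]
The same argument with $S'_5$ applies to $Y$.
\end{proof}

\section{Second estimate: sums of dilates}

Put $h\coloneqq\ent B$, and let $\bB=(B_1,\dots,B_n)$ consist of independent copies of $B$. Logarithmic bounds for sums of dilates, proved by binary expansion, go back to Bukh~\cite{bukh}; an entropic version is in~\cite{ggmt2}. We need the following precise form.

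\begin{proposition}\label{dilates}
Let $n\leq P^6$ and $q\geq1$. If $c\in\Z^n$ has entries of absolute value at most $q$, then
\[ \ent{c\cdot\bB}\leq h+(\log q+O(\log P))\delta. \]
\end{proposition}

\begin{proof}
Let $J$ be a power of $2$ with $P^7\leq J<2P^7$, and take $Z\coloneqq B^{*J^2}$ independent of $\bB$. Since $C_1$ is large,~\eqref{eq:growth} applies whenever $2^t\leq J^2$. Writing $h_j\coloneqq\ent{B^{*j}}$, we thus have $h_j-h_{j/2}\leq2\delta$ for $j=2,4,8,\dots,J^2$, and
\begin{equation}\label{Z-bounds}
\ent Z\leq h+O(\delta\log P),\qquad \D Z\leq\delta+O(\delta\log P)/\Lambda.
\end{equation}
By~\eqref{kv} the increments of $h_j$ are non-increasing, so $h_{i+1}-h_i\leq4\delta/j$ for all $i\geq j$ when $j=J$ or $j=J^2$. Apply~\eqref{triangle} to an arbitrary coupling of $Z$ and $-B$, with an independent copy of $B^{*J}$ as the intermediate variable. As $B$ is symmetric, this gives
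\begin{equation}\label{absorb}
a[B;Z]\leq(h_{J^2+J}-h_{J^2})+(h_{J+1}-h_J)\leq8\delta/J.
\end{equation}

Reducing $c$ modulo $m$ if necessary, assume $q\leq m$. Let $T\coloneqq\lfloor\log q\rfloor+1$, and write $c_i=\sum_{t<T}\epsilon_{it}2^t$ with $\epsilon_{it}\in\{0,\pm1\}$. Set
\[ W_t\coloneqq\sum_{s<t}2^s\sum_{i=1}^n\epsilon_{is}B_i,\qquad f_t\coloneqq\ent{2^tZ+W_t}. \]
We pass from $2^tZ+W_t$ to $2^tZ+W_{t+1}$ by adding at most $n$ terms $\pm2^tB_i$. At every stage $Z$ is independent of the rest of the sum, so by Lemma~\ref{dependent} each term costs at most $a[B;Z]$. One more application of that lemma, with $V=Z$, replaces $2^tZ$ by $2^{t+1}Z$. Thus $f_{t+1}\leq f_t+n\,a[B;Z]+\D Z$, and by~\eqref{absorb},
\[ \ent{c\cdot\bB}=\ent{W_T}\leq f_T\leq\ent Z+T\D Z+8Tn\delta/J. \]
Now use~\eqref{Z-bounds}, noting that $T\leq L+1=O(\Lambda)$ and $Tn=O(J)$.
\end{proof}

\section{Endgame}\label{sec:end}

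An $r\times n$ matrix over $\Z/m\Z$ is surjective exactly when its rows are independent modulo every prime $p\mid m$. A vector is \emph{primitive} if it is non-zero modulo every such prime. The group $\mathrm{GL}_n(\Z/m\Z)$ acts transitively on the surjective $r\times n$ matrices. Consequently, deleting rows from a uniformly random surjective matrix leaves a uniformly random surjective matrix. Similarly, $\mathrm{GL}_r(\Z/m\Z)$ acts transitively on the primitive vectors of length $r$.

If $n-r\geq2$, a matrix with independent uniform entries fails to be surjective with probability at most
\begin{equation}\label{surj}
\sum_pp^{r-n}\leq3\cdot2^{r-n}.
\end{equation}
Likewise, a uniform vector of length $r\geq2$ is primitive with probability at least $1-3\cdot2^{-r}$.

For a surjective $r\times n$ matrix $M$, define the \emph{excess entropy}
\[ u(M)\coloneqq\ent{M\bB}-rh. \]
It is unchanged by invertible row operations. Let $u(n,r)$ be its average over all surjective $r\times n$ matrices, with $u(n,0)=0$.

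\begin{lemma}\label{crude}
If $M$ is surjective and $n\leq P^6$, then $0\leq u(M)\leq O(P^7\delta)$.
\end{lemma}

\begin{proof}
For the upper bound, apply Proposition~\ref{dilates} to each row with $q=m$. For the lower bound, let $\pi_p$ be the projection onto the $p$-primary part of $G$, and let $\pi_{<p}$ be the sum of these projections over smaller primes. The chain rule gives
\[ \ent{M\bB}\geq\sum_{p\mid m}\ent{M\pi_p\bB\,|\,\pi_{<p}\bB}. \]
For each $p$, some $r$ columns of $M$ form a matrix that is invertible modulo $p$, and hence modulo every power of $p$. Conditioning on the $B_i$ outside these columns shows that the term for $p$ is at least $r\ent{\pi_pB|\pi_{<p}B}$. These quantities sum to $rh$.
\end{proof}

\begin{lemma}\label{excess}
If $n=P^4$ and $r=\lceil\lambda n\rceil$, then
\[ u(n,r)\leq\bigl(\lambda(1-\lambda)L+O(\log P)\bigr)n\delta. \]
\end{lemma}

\begin{proof}
Put $\rho\coloneqq m^{r/n}/6$. Call $M$ \emph{bad} if $My\equiv0\pmod m$ for some $y\in\Z^n$ with $0<\|y\|_\infty\leq\rho$. A matrix with independent uniform entries annihilates $y$ with probability $(g/m)^r$, where $g=\gcd(y_1,\dots,y_n,m)\leq\rho$. It is therefore bad with probability at most
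\[ \sum_{1\leq g\leq\rho}(3\rho/g)^n(g/m)^r\leq2^{1-n}. \]
By~\eqref{surj} and Lemma~\ref{crude}, bad matrices contribute $O(\delta)$ to $u(n,r)$.

Let $M$ be surjective and not bad, let $\mathcal C\cong(\Z/m\Z)^r$ be its row span, and let $\Gamma$ be the preimage of $\mathcal C$ in $\Z^n$. The dual lattice is
\[ \Gamma^*=\{y/m:y\in\Z^n,\ My\equiv0\ (\mathrm{mod}\ m)\}, \]
whose non-zero vectors have length greater than $\rho/m$. Banaszczyk's transference theorem~\cite{banaszczyk} says that the covering radius $\mu$ of a lattice in $\R^n$, multiplied by the minimal length of a non-zero dual vector, is at most $n/2$. Hence $\mu\leq3nm^{1-\lambda}$ for $\Gamma$.

A lattice is generated by its vectors of length at most $3\mu$: subdivide the segment from $0$ to a lattice point into pieces of length at most $\mu$, and round the endpoints to the lattice. Since $|\mathcal C|\leq2^{nL}$, at most $nL$ of these short vectors suffice to generate $\mathcal C$. Their subset sums have entries of size at most $9n^2Lm^{1-\lambda}$.

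We choose subset sums $v_1,\dots,v_{r-P}$ in turn, keeping them independent modulo every prime $p\mid m$. At each step, the span of the earlier vectors has codimension at least $P$ in the reduction of $\mathcal C$ modulo $p$. So some $P$ of the generators are independent modulo this span. Fixing the choices for the other generators shows, as in~\cite{odlyzko}, that a random subset sum lies in the span with probability at most $2^{-P}$. There are at most $L<2^P$ primes, so a suitable choice exists.

By the Chinese remainder theorem these vectors extend to a basis $v_1,\dots,v_r$ of $\mathcal C$. Apply Proposition~\ref{dilates} to each $v_i$, taking $q=m$ for the last $P$ of them. We obtain
\[ u(M)\leq\sum_{i=1}^r\bigl(\ent{v_i\cdot\bB}-h\bigr)\leq r\bigl((1-\lambda)L+O(\log P)\bigr)\delta+PL\delta. \]
This suffices, because $r\leq\lambda n+1$ and $PL\leq n$.
\end{proof}

Put $R\coloneqq P^4$. By Lemma~\ref{excess} we can fix $Q=\lambda(1-\lambda)L+O(\log P)$ with $u(R,\lceil\lambda R\rceil)\leq(Q-3)R\delta$. Since $C_1$ is large,
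\begin{equation}\label{Q-small}
Q+30\leq\Lambda\leq P.
\end{equation}
We next convert this bound on $u$ into bounds on its differences.

\begin{lemma}\label{choice}
There are $n\leq P^5$ and $r$, with $r\geq P^2$ and $n-r\geq P^2$, such that
\begin{gather}
\bigl(u(n,r)-u(n-1,r)\bigr)+\lambda\bigl(u(n,r)-u(n,r-1)\bigr)\leq(Q+1)\delta,\label{first-diff}\\
I\coloneqq2u(n,r)-u(n,r-1)-u(n,r+1)\leq2\delta/P.\label{second-diff}
\end{gather}
\end{lemma}

\begin{proof}
Among integers $1\leq n<P^6$ and $0\leq r\leq n$, minimize
\[ F(n,r)\coloneqq\frac{u(n,r)}\delta-Qn+\frac{(r-\lambda n)^2}P+\frac{n^2}R. \]
The value at $(R,\lceil\lambda R\rceil)$ is at most $-R$. At the minimum put $x\coloneqq r-\lambda n$. Since $u\geq0$ and $Q\leq P$, we have
\[ R+x^2/P+n^2/R\leq Pn. \]
Thus $P^3\leq n\leq P^5$ and $|x|\leq P\sqrt n\leq n/\sqrt P$. As $P$ is large, $r$ and $n-r$ are at least $P^2$. We may therefore compare $(n,r)$ with three of its neighbours, which gives
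\begin{align*}
u(n,r)-u(n-1,r)&\leq Q\delta+(2\lambda x+\lambda^2)\delta/P,\\
u(n,r)-u(n,r-1)&\leq(1-2x)\delta/P,\\
u(n,r)-u(n,r+1)&\leq(1+2x)\delta/P.
\end{align*}
The terms in $x$ cancel in both~\eqref{first-diff} and~\eqref{second-diff}.
\end{proof}

Fix these $n$ and $r$. Let $M^+$ be a uniformly random surjective $(r+1)\times n$ matrix, independent of $\bB$, and put
\[ (T_1,\dots,T_{r+1})\coloneqq M^+\bB,\qquad T'\coloneqq T_r+T_{r+1},\qquad \cW\coloneqq(M^+,T_1,\dots,T_{r-1}). \]
Invertible operations on the last two rows preserve the distribution of $M^+$. So, by the chain rule,
\begin{gather}
\ent{T_r|\cW}=\ent{T_{r+1}|\cW}=\ent{T'|\cW}=h+u(n,r)-u(n,r-1),\label{equal-ent}\\
\I{T_r:T_{r+1}|\cW}=\I{T_r:T'|\cW}=I.\label{equal-inf}
\end{gather}

\begin{lemma}\label{close}
We have $\dl B{T_r|\cW}\leq(Q+2)\delta$.
\end{lemma}

\begin{proof}
Let $B'$ be a new independent copy of $B$, and put
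\[ \alpha\coloneqq\ent{T_r+B'|\cW}-\ent{T_r|\cW}. \]
By~\eqref{equal-ent} and the symmetry of $B$,
\[ \dl B{T_r|\cW}=\alpha+\lambda\bigl(u(n,r)-u(n,r-1)\bigr). \]
In view of~\eqref{first-diff}, it is enough to prove that $\alpha\leq u(n,r)-u(n-1,r)+\delta$.

Let $M$ consist of the first $r$ rows of $M^+$, and write $(M,v)$ for $M$ with a column $v$ appended. The chain rule gives $\alpha=\E[u(M,v)-u(M)]$ for $v=(0,\dots,0,1)^{\mathsf T}$. After multiplying on the left by an independent uniform element of $\mathrm{GL}_r(\Z/m\Z)$, we may instead take $v$ to be a uniformly random primitive vector independent of $M$.

Write $M=(M',v_0)$, and let $\mathcal G$ be the event that $M'$ is surjective and $v_0$ is primitive. By~\eqref{surj} and the remark after it, $\mathcal G$ fails with probability $O(2^{-P^2})$. On $\mathcal G$, inequality~\eqref{kv} in the group $G^r$ gives
\[ u(M',v_0,v)-u(M',v_0)\leq u(M',v)-u(M'). \]
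Conditioned on $\mathcal G$, the matrix $M'$ is uniformly random among surjective matrices, and $(M',v)$ has the same distribution as $M$. Take expectations, using Lemma~\ref{crude} for the complement of $\mathcal G$. This gives
\[ \alpha\leq u(n,r)-u(n-1,r)+O(2^{-P^2}P^7\delta), \]
and the last term is at most $\delta$ because $P$ is large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
For $(w,z)$ drawn from $(\cW,T')$, let
\[ V=V_{w,z}\coloneqq(T_r\,|\,\cW=w,\ T'=z). \]
Under the same conditioning, $T_{r+1}$ is distributed as $z-V$. Apply~\eqref{bsg} to $(T_r,T_{r+1})$ conditioned on $\cW=w$, and average over $w$. By~\eqref{equal-ent} and~\eqref{equal-inf}, we get $\E\,\dist V{-V}\leq3I$. Hence~\eqref{D-upper}, \eqref{self} and~\eqref{second-diff} give
\[ \Lambda\,\E\,\D V\leq9\Lambda I\leq18\delta. \]
By Lemma~\ref{close}, \eqref{conditioning} and~\eqref{equal-inf},
\[ \E\,\dl BV\leq(Q+2)\delta+I\leq(Q+3)\delta. \]
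On the other hand, minimality, the triangle inequality and Proposition~\ref{growth} show that
\[ 0\leq\tau[V;V]-\tau[X;Y]\leq\Lambda\D V-\Lambda\delta+8\delta+\dl BV. \]
Averaging gives $\Lambda\delta\leq(Q+29)\delta$. This contradicts~\eqref{Q-small}, so $\delta=0$.
\end{proof}

\appendix

\section{Entropy inequalities}\label{app:entropy}

The basic inequalities below hold in any abelian group, and are proved in~\cite[Appendix A]{ggmt}. If $U,V,W$ are independent, then $\ent{U+V}\geq\max(\ent U,\ent V)$, and we have the Kaimanovich--Vershik--Madiman inequality
\begin{equation}\label{kv}
\ent{U+V+W}-\ent{U+V}\leq\ent{V+W}-\ent V.
\end{equation}
The first of these shows that $\operatorname{d}_\lambda$ is non-negative and that $|\ent U-\ent V|\leq2\D{U;V}$.

The Ruzsa triangle inequality, in the form noted in~\cite{gmt}, states that
\begin{equation}\label{triangle}
\ent{U-V}\leq\ent{U-W}+\ent{W-V}-\ent W
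\end{equation}
whenever $W$ is independent of the pair $(U,V)$. The variables $U$ and $V$ may be dependent. It follows that $\dl UV\leq\dl UW+\dl WV$, and that
\begin{gather}
\D V\leq\dist VW+\dist W{-V},\label{D-upper}\\
\dl VV=\dist VV\leq2\dist V{-V}\leq2\D V.\label{self}
\end{gather}

Conditional distances are defined by averaging over the values of the conditioning variables, independently for the two arguments. Since conditioning does not increase entropy,
\begin{equation}\label{conditioning}
\dl U{V|W}\leq\dl UV+(1-\lambda)\I{V:W}.
\end{equation}

Finally, the entropic Balog--Szemer\'edi--Gowers lemma~\cite[Lemma A.2]{ggmt} says that for any jointly distributed $U,V$, with $s$ drawn from $S=U+V$,
\begin{equation}\label{bsg}
\E\,\dist{(U|S=s)}{(V|S=s)}\leq3\I{U:V}+2\ent S-\ent U-\ent V.
\end{equation}

\section{From random variables to sets}

Here we prove the upper bounds in Theorems~\ref{main} and~\ref{tradeoff}, adapting~\cite[Appendix B]{ggmt}. Every coupling of $U_A$ with itself has its sum in $A+A$, so $\D{U_A}\leq\log K$. Theorem~\ref{maximal} provides $H$ with
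\[ \ent{U_A-U_H}\leq\lambda\log|A|+(1-\lambda)\log|H|+\Lambda'\log K, \]
where $U_A,U_H$ are independent and $\Lambda'=\lambda(1-\lambda)L+O(\ell)$. Some value $x$ of $U_A-U_H$ has probability at least $2^{-\ent{U_A-U_H}}$. For this $x$, the set $A'\coloneqq A\cap(H+x)$ has size at least $K^{-\Lambda'}|A|^{1-\lambda}|H|^\lambda$.

Choose one element of $A$ in each coset of $H$ that meets $A$. The translates of $A'$ by these elements are disjoint subsets of $A+A$. Therefore $|A'|\,|A+H|/|H|\leq K|A|$, which rearranges to
\[ \Bigl(\frac{|A+H|}{|H|}\Bigr)^{1-\lambda}\Bigl(\frac{|A+H|}{|A|}\Bigr)^{\lambda}\leq K^{\Lambda'+1}. \]
This is~\eqref{eq:tradeoff}. Both ratios are at least $1$, so the two separate bounds in Theorem~\ref{tradeoff} follow.

For Theorem~\ref{main}, take $\lambda=\frac12$. If $|H|\leq|A|$ there is nothing more to prove. Otherwise a composition series of $H$ contains a subgroup $H'$ with $|A|/m<|H'|\leq|A|$. Then $A+H$ is a union of at most $m|A+H|/|A|\leq mK^{L/2+O(\ell)}$ cosets of $H'$.

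\section{Lower bounds}

\subsubsection*{Theorem~\ref{tradeoff}}
Let $w\coloneqq\lceil m^\lambda\rceil$ and $A\coloneqq\{0,\dots,w-1\}^n\subseteq G\coloneqq(\Z/m\Z)^n$, so that we may take $K=2^n$. Given $H\leq G$, let $q_i\leq m$ be the order of the basis vector $e_i$ modulo $H+\langle e_1,\dots,e_{i-1}\rangle$. The vectors $x$ with $0\leq x_i<\min(w,q_i)$ for all $i$ are distinct modulo $H$. So $A$ meets at least $\prod_iq_i^\lambda=|G/H|^\lambda$ cosets. As $w\leq2m^\lambda$,
\[ |A+H|\geq m^{\lambda n}|H|^{1-\lambda}\geq K^{\lambda(1-\lambda)L-1}|A|^\lambda|H|^{1-\lambda}. \]

\subsubsection*{Theorem~\ref{entropic}}
Let $X_1=X_2=X$ be a binomial variable $\mathrm{Bin}(m,\frac12)$ reduced modulo $m$. The standard estimate $\ent{\mathrm{Bin}(j,\frac12)}=\frac12\log(\pi ej/2)+O(1/j)$ gives $\ent X=L/2+O(1)$ and $\dist XX\leq\frac12+O(1/m)$. Let $H\leq\Z/m\Z$ have index $q$. By unimodality, each coset of $H$ has probability at most $1/q+O(m^{-1/2})$. Hence
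\[ \dist X{U_H}\geq\min(\log q,L/2)+\tfrac12\log(m/q)-L/4-O(1)\geq L/4-O(1). \]

\subsubsection*{Theorem~\ref{main}}
Boxes are not enough here: they meet coordinate subgroups in many points, and give only the constant $\frac14$. We use a ball in a lattice that has no dense sublattices. Write $\det\Delta$ for the covolume of a discrete group $\Delta\leq\R^n$ in its span. We need two known results.

\begin{enumerate}
\item[(a)] (Shapira and Weiss~\cite{sw}.) There is an absolute constant $0<c\leq1$ such that, for all large $n$, some lattice $\Gamma\leq\R^n$ of determinant $1$ has $(\det\Delta)^{1/r}\geq cn^{(n-r)/(2n)}$ for every $\Delta\leq\Gamma$ of rank $r\geq1$.
\item[(b)] (Regev and Stephens-Davidowitz~\cite{rsd}.) If every subgroup of a lattice $\Gamma'\leq\R^n$ has determinant at least $1$, then $\sum_{y\in\Gamma'}e^{-\pi t^2\|y\|^2}\leq\frac32$, where $t=10(\ln n+2)$.
\end{enumerate}

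We may assume that $m$ is large. Take $n\coloneqq\lceil(m/c^2)^L\rceil$, so that $t=O(L^2)$, and take $\Gamma$ as in~(a).

Suppose that $0<s\leq\sqrt m$, and that all non-zero subgroups $\Delta$ of a lattice $\Gamma'\leq\R^n$ satisfy $(\det\Delta)^{1/\operatorname{rank}\Delta}\geq s$. Applying~(b) to $\Gamma'/s$ and taking differences, we see that a ball of radius $s\sqrt n/t$ contains at most $\frac32e^{4\pi n}$ points of $\Gamma'$. A ball of radius $\sqrt{mn}$ is covered by $(1+2t\sqrt m/s)^n$ such balls. So the number of points of $\Gamma'$ in it is at most
\begin{equation}\label{count}
L^{O(n)}(\sqrt m/s)^n.
\end{equation}

Let $\Omega$ be the ball about $0$ of volume $m^{n/2}$. Its radius is at most $\frac12\sqrt{mn}$. The average of
\[ |\Gamma\cap(\Omega+x)|-2^{-n-1}|\Gamma\cap(2\Omega+2x)| \]
over $x\in\R^n/\Gamma$ is $\frac12m^{n/2}$. Hence, for some $x$, the set $A_0\coloneqq\Gamma\cap(\Omega+x)$ satisfies
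\[ |A_0|\geq\tfrac12m^{n/2},\qquad |A_0+A_0|\leq2^{n+1}|A_0|. \]
By~\eqref{count} with $s=c$, we also have $|A_0|\leq L^{O(n)}m^{n/2}$. Non-zero vectors of $m\Gamma$ have length at least $\frac12cm\sqrt n>\sqrt{mn}$. Thus $A_0$ maps injectively onto a set $A\subseteq\Gamma/m\Gamma\cong(\Z/m\Z)^n$, whose doubling is at most $2^{n+1}$.

Let $H=\Gamma'/m\Gamma$ be a subgroup with $|H|\leq|A|$. Then
\[ \det\Gamma'=m^n/|H|\geq L^{-O(n)}m^{n/2}. \]
We claim that every $\Delta\leq\Gamma'$ of rank $r\geq1$ has $(\det\Delta)^{1/r}\geq L^{-O(1)}\sqrt m$. If $n-r\geq n/L$, this follows from~(a) and the choice of $n$. Otherwise let $E$ be the span of $\Delta$, and let $\varpi$ be the orthogonal projection onto $E^\perp$. Since $m\Gamma\leq\Gamma'$,
\[ \frac{\det\Gamma'}{\det\Delta}\leq\det\varpi\Gamma'\leq m^{n-r}\det\varpi\Gamma=\frac{m^{n-r}}{\det(\Gamma\cap E)}\leq(2/c)^n. \]
As $r\geq n/2$, the claim follows in this case too.

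By~\eqref{count}, each coset of $H$ contains at most $L^{O(n)}$ elements of $A$. Therefore
\[ m\,2^{(n+1)C(m)}\geq m^{n/2}L^{-O(n)}, \]
and so $C(m)\geq L/2-O(\ell)$. This completes the proof of Theorem~\ref{main}.

\end{document}
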